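# All-Pairs Minimum Cut Values with Polylogarithmic Error under Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time $(\varepsilon,\delta)$-differentially private algorithm that releases the minimum $u$–$v$ cut value of every pair of vertices in a weighted $n$-vertex graph, with additive error $\mathrm{polylog}(n/\delta)/\varepsilon$. The best previous bound was $\widetilde O(\sqrt n/\varepsilon)$, even for a single source, and the known lower bound is $\Omega(\log^{3/2}n/\varepsilon)$. This closes, up to polylogarithmic factors, the exponential gap left open by Aamand et al. (2026).

## 1. Introduction

Let $V$ be a public set of $n\ge2$ vertices. A graph is a vector $w\in\mathbb R_{\ge0}^{\binom V2}$. Graphs $w,w'$ are *neighbors* if $\|w-w'\|_1\le1$, which includes the usual notion of changing one edge weight by at most 1. A mechanism $M$ is $(\varepsilon,\delta)$-DP if
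$$\Pr[M(w)\in\mathcal E]\le e^\varepsilon\Pr[M(w')\in\mathcal E]+\delta$$
for all neighbors and all events $\mathcal E$.

Let $\lambda_w(u,v)$ be the minimum $u$–$v$ cut value. We want to release all $\binom n2$ of these numbers.

### Previous results

- Releasing a vertex partition that realizes even one minimum $u$–$v$ cut requires error $\Omega(n)$ [DMN23]. Synthetic graphs that preserve all cuts, such as those of [LUZ23], therefore have at least linear error.
- Aamand et al. [A+25] obtained error $\widetilde O(n/\varepsilon)$ for all pairs with a pure-DP Gomory–Hu tree. They asked whether the values alone admit polynomially smaller error.
- The best known bound is due to Aamand, Chen, Dalirrooyfard, Mitrović, Silwal and Xu [A+26]. Their error is $O(\sqrt{n\log(1/\delta)}\,\log n/\varepsilon)$ with high probability.
- The same paper proves that expected error $\Omega(\log^{3/2}n/\max\{\varepsilon,\delta\})$ is necessary for $n^{-1+\Omega(1)}<\varepsilon<1$ and $\delta$ below a small constant, even for a single source.

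The authors of [A+26] pose two open problems: narrow this exponential gap, and improve on $\widetilde O(\sqrt n)$ for a single source. We answer both.

### New result

**Theorem 1.** For all $\varepsilon\in(0,1]$ and $\delta\in(0,1/2]$ there is a polynomial-time $(\varepsilon,\delta)$-DP mechanism that, on every graph $w$, outputs $\hat\lambda$ such that with probability at least $1-\delta$,
$$\lambda_w(u,v)\le\hat\lambda(u,v)\le\lambda_w(u,v)+O\!\left(\frac{\log^3n\,\log^3(n/\delta)}{\varepsilon}\right)\qquad\text{for all }u\ne v.$$

There is no assumption on the weights. For $\delta=n^{-O(1)}$ the error is $O(\log^6n/\varepsilon)$. Running time is measured in the usual model with real arithmetic and exact sampling.

### Approach and credit

We start from the key idea of Liu, Upadhyay and Zou [LUZ23]: sample a hidden sparse support with exponential weights, treat it as public, and add Laplace noise only on that support. Their support consists of edges. Ours consists of partial descriptions of near-minimum cuts, which we call labels.

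One edge can affect $\Omega(n)$ labels, so the idea does not apply directly. We add three ingredients.

1. **A logarithmic size penalty.** We add $\beta\ln|X|$ to the value of each cut $X$. If the penalized connectivities are known to within a small fraction of $\beta$, then the relevant labels form chains. Each vertex meets at most two chains, and neighboring graphs have the same chains in the same order.
2. **A support sampler for hidden chains.** We sample a random search tree on each chain and measure each label relative to its parent. The total sensitivity at each depth is at most 4.
3. **Path following.** The improved estimates allow a slightly smaller $\beta$. After $O(\log^2n)$ rounds, $\beta$ is polylogarithmic.

We also borrow several known ideas. Restricting the exponential mechanism [MT07] to near-minimum cuts is from [GLMRT10]. Measuring differences along a tree is from [DNPR10, CSS11]. A linear size penalty is used in [A+25] to balance a recursion. The coarse initial estimate is as in [A+26], and the enumeration of cuts follows [VY92]. The proof below uses only standard facts about cuts, maximum flows and the Laplace distribution.

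## 2. Penalized cuts and labels

A set $X$ *splits* $C$ if both $C\cap X$ and $C\setminus X$ are nonempty. For a graph $x$, let $c_x(X)$ be the total weight of the edges that $X$ splits. We use three classical inequalities:
$$c(X\cap Y)+c(X\cup Y)\le c(X)+c(Y),\tag{1}$$
$$c(X\setminus Y)+c(Y\setminus X)\le c(X)+c(Y),\tag{2}$$
$$\sum_{i=1}^3c(Z_i)\le\sum_{i=1}^3c(X_i),\quad\text{where }Z_i=(X_j\cap X_l)\setminus X_i,\ \{i,j,l\}=\{1,2,3\}.\tag{3}$$
To check (3), note that the $Z_i$ are disjoint. An edge leaving some $Z_i$ is split by at least one $X_j$, and an edge joining two different $Z_i$ is split by two.

Given a scale $\gamma\ge3$, put $\beta=10^4\gamma$. For nonempty $X$ define
$$g_x(X)=c_x(X)+\beta\ln|X|,\qquad \kappa_x^\gamma(u,v)=\min\{g_x(X):X\text{ splits }\{u,v\}\}.$$
Directly from the definition,
$$0\le\kappa_x^\gamma-\lambda_x\le10^4\gamma\ln n,\qquad|\kappa_x^\gamma-\kappa_{x'}^{\gamma'}|\le\|x-x'\|_1+10^4|\gamma-\gamma'|\ln n.\tag{4}$$

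For real $N\ge1$, replace the logarithm by its tangent at $N$:
$$h_x(X)=c_x(X)+\beta\left(\ln N+\frac{|X|}N-1\right)=g_x(X)+\beta\,\psi\!\left(\frac{|X|}{N}\right),$$
where $\psi(t)=t-1-\ln t\ge0$.

The function $h_x$ is submodular. Up to an additive constant, it is the cut function obtained by joining every vertex to a new sink with weight $\beta/N$. If some vertices are forced into $X$ and others out of it, then $h_x$ has a unique inclusion-minimal minimizer, and one maximum flow finds it. Minimizing over $N\in\{1,\dots,n\}$ computes $\kappa_x^\gamma$ exactly.

A **context** consists of $\gamma$, $N$, a residue $r\in\{0,\dots,14\}$, and a real function $L$ on unordered pairs. It determines the following objects.

- The *levels* are the numbers $k\in\gamma(r+15\mathbb Z)$.
- The *$k$-classes* are the connected components of the graph on $V$ whose edges are the pairs with $L(u,v)\ge k-8\gamma$. Classes at higher levels refine those at lower levels.
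- A *label* is a triple $o=(k,C,A)$, where $k$ is a level, $C$ is a $k$-class and $A\subset C$. We require a *witness*: a pair $u\in A$, $v\in C\setminus A$ with $k\le L(u,v)<k+\gamma$.

A set $X$ is *feasible* for $o$ if $X\cap C=A$. Let $F_x(o)$ be the minimum of $h_x$ over feasible sets, and let $X_x(o)$ be the inclusion-minimal minimizer. The *slack* of $o$ is $s_x(o)=F_x(o)-k$.

## 3. Structure of low-slack labels

Fix a context and a graph $x$ with
$$\|L-\kappa_x^\gamma\|_\infty\le\gamma.\tag{5}$$
We omit the subscript $x$ until Lemma 6.

A *representative* of $o=(k,C,A)$ is a feasible set $X$ with $h(X)\le k+5\gamma$. A label is *tight* if it has a representative. We record four facts.

- **(P1)** If $Z$ splits a witness of a level-$k$ label, then $g(Z)\ge k-\gamma$. This follows from (5).
- **(P2)** If $Z$ splits a $k$-class, then $g(Z)\ge k-9\gamma$. Indeed, $Z$ splits a pair with $L\ge k-8\gamma$.
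- **(P3)** A representative of a level-$k$ label splits no class of a higher level. Otherwise (P2) gives $h\ge g\ge k+6\gamma$.
- **(P4)** If $X$ is feasible for a level-$k$ label and $h(X)\le k+11\gamma$, then $0.9N<|X|<1.1N$. Indeed, (P1) gives $\psi(|X|/N)\le0.0012$, whereas $\psi>0.004$ outside $(0.9,1.1)$.

When considering two labels $o=(k,C,A)$ and $o'=(k',C',A')$, we call a set *silent* if it splits no class of level $\min\{k,k'\}$. A silent set splits neither $C$ nor $C'$.

Let $X,Y$ be feasible for $o,o'$. Neither $X\setminus Y$ nor $X\cap Y$ can contain all of $C$ or all of $C'$. This gives two more facts.

- **(S1)** If $X\setminus Y$ is silent, it is disjoint from $C\cup C'$. Then $X\cap Y$ is feasible for $o$ and $X\cup Y$ is feasible for $o'$.
- **(S2)** If $X\cap Y$ is silent, it is disjoint from $C\cup C'$. Then $X\setminus Y$ is feasible for $o$ and $Y\setminus X$ is feasible for $o'$.

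Call two representatives *linked* if $|X\cap Y|\ge N/10$.

**Lemma 2 (uncrossing).** Let $X,Y$ represent $o,o'$. If they are linked, then $X\setminus Y$ or $Y\setminus X$ is silent. If they are not linked, then $X\cap Y$ or $X\cup Y$ is silent.

*Proof.* Assume $k\le k'$. Let $Z_1,Z_2$ be the two sets in the relevant conclusion, and suppose neither is silent. We claim that
$$g(Z_1)+g(Z_2)\ge k+k'-18\gamma.$$
For $k=k'$ this is (P2). For $k<k'$, (P3) shows that $C'$ is contained in $X$ or disjoint from $X$. In the first case both $X\setminus Y$ and $X\cap Y$ split $C'$. In the second case both $Y\setminus X$ and $X\cup Y$ do. So one $Z_i$ splits a $k'$-class and the other splits a $k$-class, and (P2) proves the claim.

We also have $g(X)+g(Y)\le k+k'+10\gamma$. Using (1) or (2), we get
$$\frac{|Z_1||Z_2|}{|X||Y|}\ge e^{-28\gamma/\beta}>0.99.$$
By (P4), this ratio is at most $(10/11)^2$ in the linked case and at most $0.1\cdot2.2/0.81$ in the other case. Both are contradictions. ∎

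**Lemma 3 (groups).** Being linked is an equivalence relation on representatives, and any two representatives of one label are linked.

*Proof.* Suppose $X,Y$ are linked or represent the same label. After possibly exchanging their roles, $X\cap Y$ is feasible for $o$ and $X\cup Y$ is feasible for $o'$. This is immediate for a single label, and otherwise follows from Lemma 2 and (S1). By submodularity and (P1),
$$h(X\cap Y)\le(k+5\gamma)+(k'+5\gamma)-(k'-\gamma)=k+11\gamma.$$
So $|X\cap Y|>0.9N$ by (P4). If $X$ and $Z$ are both linked to $Y$, it follows that $|X\cap Z|>1.8N-|Y|>0.7N$. ∎

The tight labels therefore fall into **groups**. Whether two labels share a group can be read from any pair of their representatives.

For distinct labels in one group, write $o\prec o'$ if some representative of $o$ is contained in some representative of $o'$.

**Lemma 4 (order).** For distinct $o,o'$ in one group, exactly one of $o\prec o'$ and $o'\prec o$ holds. If $o\prec o'$, then $X(o)\subsetneq X(o')$. In particular, $\prec$ totally orders each group.

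*Proof.* We first show that the minimizers $X=X(o)$ and $Y=X(o')$ are nested. They are linked, so by symmetry assume that $X\setminus Y$ is silent. By (S1), $h(X\cap Y)\ge h(X)$ and $h(X\cup Y)\ge h(Y)$. Submodularity forces equality in both, and minimality of $X$ gives $X\subseteq Y$.

It remains to show that the two relations cannot both hold. This also rules out $X(o)=X(o')$.

Assume $k\le k'$. Suppose that $X,X'$ represent $o$ and $Y,Y'$ represent $o'$, with $X\subseteq Y$ and $Y'\subseteq X'$. Let $(u,v)$ and $(u',v')$ be witnesses of $o$ and $o'$. Then
$$u,u'\in X'\cap Y,\qquad v\notin X',\qquad v'\notin Y.$$
Apply Lemma 2 and (S1) to the linked sets $X',Y$. If $Y\setminus X'$ is silent, then $v\notin Y$. If $X'\setminus Y$ is silent, then $v'\notin X'$. In either case some $S\in\{X',Y\}$ contains $u,u'$, omits $v,v'$, and has $g(S)\le k'+5\gamma$.

We claim that $u'\in C$. Otherwise $L(u,u')<k-8\gamma$, so by (5) some $Z$ splits $\{u,u'\}$ with $g(Z)<k-7\gamma$. By (P1), $Z$ splits neither witness. It therefore contains one witness and is disjoint from the other. Then $S\cap Z$ splits the former and $S\cup Z$ splits the latter. Using (P1), (1) and $|S\cap Z||S\cup Z|\le|S||Z|$,
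$$k+k'-2\gamma\le g(S\cap Z)+g(S\cup Z)\le g(S)+g(Z)<k+k'-2\gamma.$$
This contradiction proves the claim.

Now $u'\in X'\cap C=X\cap C$, while $v'\notin Y\supseteq X$. So $X$ splits $C'$, and (P3) gives $k=k'$. The classes $C,C'$ share $u'$, so they are equal. The two inclusions then give $A\subseteq A'\subseteq A$. Hence $o=o'$, a contradiction. ∎

**Lemma 5 (overlap).** Each vertex belongs to minimizers $X(o)$ from at most two groups. Consequently there are at most $2n$ tight labels.

*Proof.* Let $X=X(o)$ and $Y=X(o')$ be intersecting minimizers from different groups. By (2) and the positive size term in $h$,
$$h(X\setminus Y)+h(Y\setminus X)<h(X)+h(Y).$$
By (S2) and optimality, $X\cap Y$ is not silent. By Lemma 2, $X\cup Y$ is silent, so it contains $C$ and $C'$. In particular, the witness $(u,v)$ of $o$ has $v\in Y$.

Now suppose minimizers $X_1,X_2,X_3$ from three different groups share a vertex. Let their levels be $k_i$ and their witnesses $(u_i,v_i)$. By the previous paragraph, the set $Z_i$ in (3) contains $v_i$, and it omits $u_i$. Also $|Z_i|<N/10<|X_i|/9$. By (P1) and (3),
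$$\sum_i(k_i-\gamma)\le\sum_ig(Z_i)\le\sum_i(k_i+5\gamma)-3\beta\ln9,$$
which is false.

Finally, by Lemma 4 a group has at most as many labels as its largest minimizer has vertices. These largest minimizers have total size at most $2n$. ∎

**Lemma 6 (stability).** Suppose that
$$\|L-\kappa_w^\gamma\|_\infty\le\gamma-1.\tag{6}$$
Let $w'$ be a neighbor of $w$, and let $w_t=w+t(w'-w)$ for $t\in[0,1]$. Put $\mathcal O=\{o:s_w(o)\le4\gamma+1\}$. Then every $w_t$ satisfies (5), and every label in $\mathcal O$ is tight for $w_t$. Restricted to $\mathcal O$, the groups and their orders do not depend on $t$.

*Proof.* Condition (5) follows from (4). Since $|h_{w_t}-h_w|\le1$, each $o\in\mathcal O$ has $s_{w_t}(o)\le4\gamma+2$ and
$$h_w(X_{w_t}(o))\le k+4\gamma+3\le k+5\gamma.$$
So $X_{w_t}(o)$ represents $o$ for both $w_t$ and $w$. By Lemmas 3 and 4, the intersections and inclusions among these sets determine the groups and orders for both graphs. ∎

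## 4. The support sampler

Let $\Lambda=\lceil K\ln(n/\delta)\rceil$, where $K$ is a sufficiently large absolute constant. Given a context, set
$$D=8\Lambda,\qquad p=e^{-\Lambda},\qquad b=\frac{\gamma}{128\Lambda^2}.$$
The *candidates* on input $x$ are the labels with $s_x(o)\le4\gamma$. We write $\mathrm{Lap}(b)$ for the distribution with density $e^{-|z|/b}/(2b)$.

**Sampler on input $x$.**

1. List the candidates and their minimizers $X_x(o)$. Abort if there are more than $2n$.
2. Group the candidates by the relation $|X_x(o)\cap X_x(o')|\ge N/10$. Order each group by strict inclusion of minimizers. Abort if this does not give a partition into totally ordered groups.
3. For each group $I$, call $\mathrm{Visit}(I,0,0)$.

**Visit$(I,\theta,d)$**, for a list $I$, offset $\theta$ and depth $d$.

1. If $d=D$, return.
2. Give each $o\in I$ the weight $\omega(o)=\exp\big(-(s_x(o)+\theta-3\gamma)_+/b\big)$. Let $W=p+\sum_{o\in I}\omega(o)$.
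3. With probability $p/W$, *stop* and return. Otherwise choose a *pivot*, where $o\in I$ has overall probability $\omega(o)/W$.
4. Set $\theta'=\theta+b\Lambda+\mathrm{Lap}(b)$. Publish the pivot $o$ and the value $y_o=F_x(o)+\theta'$.
5. Call Visit with offset $\theta'$ and depth $d+1$ on the part of $I$ before $o$, and again on the part after $o$.

The *transcript* is the unordered set of nonempty binary trees of published pairs $(o,y_o)$, with left and right children distinguished. A group that stops at its root leaves no record. The lists and minimizers are never published. By Section 3, the sampler does not abort when (5) holds.

**Running time.** Each ordered pair $(u,v)$ can be a witness for at most one choice of $(k,C)$. Force $u$ in and $v$ out, then branch on the other vertices of $C$ one at a time. Prune a partial assignment when its minimum $h_x$ exceeds $k+4\gamma$. Every surviving assignment extends to a candidate. So $O(n^4)$ maximum flows either list all candidates or find $2n+1$ of them.

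Call a transcript **good for $w$** if the run on $w$ that produces it satisfies the following.

- **(G1)** Every Laplace draw has absolute value at most $b\Lambda$.
- **(G2)** Every published label has $s_w(o)\le4\gamma-1$.
- **(G3)** Every label with $s_w(o)\le2.5\gamma$ is published.

These conditions are determined by $w$ and the transcript. Under (G1), offsets never decrease along a branch, and they lie in $[0,2b\Lambda D]=[0,\gamma/8]$. Hence
$$F_w(o)\le y_o\le F_w(o)+\gamma/8.\tag{7}$$

**Lemma 7 (accuracy).** Under (6), the transcript on $w$ is good except with probability $O(n^2\Lambda e^{-\Lambda})$.

*Proof.* Each candidate is published at most once, so we may draw one Laplace variable per candidate in advance. Except with probability $2ne^{-\Lambda}$, all have absolute value at most $b\Lambda$. Condition on any such values. Then (G1) holds.

A label violating (G2) has weight at most $e^{-(\gamma-1)/b}\le e^{-64\Lambda^2}$. It takes part in at most $D$ draws, and each selects it with probability at most $e^{-64\Lambda^2}/p\le e^{-\Lambda}$.

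Now fix $o^*$ with $s_w(o^*)\le2.5\gamma$. Its weight is always 1, so the probability that some visit containing it stops is at most $Dp$. For $0\le d\le D$, let $U_d$ be the total weight of the depth-$d$ list containing $o^*$, or $0$ if there is no such list.

Given that a pivot is drawn, with probability at least $1/2$ it leaves at most $3/4$ of the current weight on each side. Weights do not increase with depth. Thus $\mathbb E\,U_{d+1}\le\frac78\mathbb E\,U_d$, and
$$\Pr[U_D\ge1]\le2n(7/8)^{8\Lambda}\le2ne^{-\Lambda}.$$
If no visit containing $o^*$ stops and $U_D<1$, then $o^*$ is published. A union bound over at most $2n$ candidates finishes the proof. ∎

Let $P_x(\tau)$ be the density of transcript $\tau$ on input $x$, with respect to counting measure on labeled forests and Lebesgue measure on the values.

**Lemma 8 (likelihood ratio).** Assume (6). If $w'$ is a neighbor of $w$ and $\tau$ is good for $w$, then
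$$P_w(\tau)\le\exp\!\left(\frac{12288\,\Lambda^3}{\gamma}+12n^2e^{-\Lambda}\right)P_{w'}(\tau).$$

*Proof.* **A common description of the two runs.** The set $\mathcal O$ of Lemma 6 contains the candidates of both inputs and has at most $2n$ elements. Its groups and orders are common to all $w_t$.

The transcript determines a collection of visits $\nu$ of depths $0,\dots,D-1$. There is one root for each group of $\mathcal O$, and each published pivot of depth less than $D-1$ has two children. A visit with no recorded pivot is a stop. There are at most $6n$ visits.

Let $J_\nu$ be the labels of $\mathcal O$ in the group of $\nu$ that lie on the appropriate side of every ancestor pivot. On input $x\in\{w,w'\}$, the actual list at $\nu$ is
$$I^x_\nu=\{o\in J_\nu:s_x(o)\le4\gamma\}.$$
By (G2), the pivot of $\nu$, if there is one, belongs to both lists.

Let $\pi$ be the pivot of the parent of $\nu$. For $o\in J_\nu$ of level $k$, put
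$$a^x_\nu(o)=F_x(o)-F_x(\pi)+y_\pi,\qquad\omega_\nu^x(o)=e^{-(a_\nu^x(o)-k-3\gamma)_+/b}.$$
At a root, put $a^x_\nu(o)=F_x(o)$ instead. Let $W^x_\nu=p+\sum_{o\in I^x_\nu}\omega^x_\nu(o)$.

Then $P_x(\tau)$ is a product over visits. A stop contributes $p/W^x_\nu$, which equals 1 when the list is empty. A pivot $o$ contributes
$$\frac{\omega_\nu^x(o)}{W^x_\nu}\cdot\frac1{2b}\exp\!\left(-\frac{|y_o-a^x_\nu(o)-b\Lambda|}b\right).$$

**One visit.** Let $\Delta_\nu=\max_{o\in J_\nu}|a^w_\nu(o)-a^{w'}_\nu(o)|$, with $\Delta_\nu=0$ if $J_\nu$ is empty. The pivot weight and the Laplace density each change by a factor of at most $e^{\Delta_\nu/b}$.

Offsets on $w$ are nonnegative by (G1). So each $o\in J_\nu\setminus I^w_\nu$ has $\omega^w_\nu(o)\le e^{-\gamma/b}\le pe^{-\Lambda}$. Therefore
$$W^{w'}_\nu\le e^{\Delta_\nu/b}\Big(p+\sum_{o\in J_\nu}\omega^w_\nu(o)\Big)\le e^{\Delta_\nu/b}\,W^w_\nu\,(1+2ne^{-\Lambda}).$$
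Multiplying over visits gives
$$P_w(\tau)\le\exp\Big(\frac3b\sum_\nu\Delta_\nu+12n^2e^{-\Lambda}\Big)P_{w'}(\tau).\tag{8}$$

**Total sensitivity.** We show that $\sum_\nu\Delta_\nu\le4D$. Write $X_t=X_{w_t}$ and $z=w'-w$.

Let $o^-$ and $o^+$ be the ancestor pivots that bound the position of $\nu$ most closely from below and from above. If there is no lower one, interpret $X_t(o^-)$ as $\emptyset$. If there is no upper one, let $o^+$ be the last label of the group in $\mathcal O$. Define the region
$$R_\nu(t)=X_t(o^+)\setminus X_t(o^-).$$
The parent pivot $\pi$ is one of $o^-,o^+$. By Lemmas 4 and 6, for every $o\in J_\nu$ the symmetric difference of $X_t(o)$ and $X_t(\pi)$ lies in $R_\nu(t)$. This also holds at a root if we read $X_t(\pi)$ as $\emptyset$.

The function $t\mapsto F_{w_t}(o)$ is a minimum of finitely many affine functions. Except at finitely many $t$, its derivative is the slope of any minimizer, namely the sum of $z_e$ over the edges split by $X_t(o)$. An edge with no endpoint in $R_\nu(t)$ contributes equally to the derivatives for $o$ and $\pi$. Hence
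$$\Delta_\nu\le\int_0^1\sum_{e:\ e\cap R_\nu(t)\ne\emptyset}|z_e|\,dt.\tag{9}$$

Two distinct visits of the same depth and group lie on opposite sides of the pivot $\rho$ of their last common ancestor. One of their regions is contained in $X_t(\rho)$ and the other is disjoint from it, so the regions are disjoint.

By Lemma 5 applied to $w_t$, each vertex therefore lies in at most two regions of any one depth. Each edge meets at most $4D$ regions in total. Summing (9) gives $\sum_\nu\Delta_\nu\le4D\|z\|_1\le4D$.

Since $12D/b=12288\Lambda^3/\gamma$, the lemma follows from (8). ∎

## 5. The mechanism and proof of Theorem 1

Let $\mathcal N=\{1.005^j:j\in\mathbb Z_{\ge0},\ 1.005^j\le n\}$, so $|\mathcal N|=O(\log n)$. Set
$$\eta=\frac1{4\cdot10^4\ln n},\qquad\gamma_*=\frac{4\cdot10^5\,|\mathcal N|\,\Lambda^3}{\eta\,\varepsilon},\qquad\gamma_i=(1-\eta)^i\,n^2\gamma_*.$$
Let $T$ be the largest index with $\gamma_T\ge\gamma_*$. Then $T=O(\log^2n)$ and $\gamma_T\le2\gamma_*$.

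**Mechanism.**

1. Publish $\tilde w$, obtained by adding independent $\mathrm{Lap}(2/\varepsilon)$ noise to every coordinate of the input. Let $L_0=\kappa^{\gamma_0}_{\tilde w_+}$, where $\tilde w_+$ is the coordinatewise positive part.
2. For $i=0,\dots,T$:
   - Run the sampler on the input in each of the $15|\mathcal N|$ contexts $(\gamma_i,N,r,L_i)$, with $N\in\mathcal N$ and $r\in\{0,\dots,14\}$.
   - Let $L_{i+1}(u,v)$ be the least $y_o$ over the labels $o=(k,C,A)$ published in this round such that $u,v\in C$ and $A$ splits $\{u,v\}$.
3. Output $\hat\lambda=L_{T+1}$.

If a sampler aborts, or some pair has no such label, the mechanism halts and outputs zeros. It runs in polynomial time. Every context, and the output, is a function of the published transcript.

Call the full transcript *good for $w$* if $\|\tilde w-w\|_\infty\le2\Lambda/\varepsilon$ and every sampler transcript is good for $w$.

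**Lemma 9 (invariant).** If the transcript before round $i$ is good for $w$, then (6) holds in round $i$. If round $i$ is good as well, then
$$\kappa_w^{\gamma_i}\le L_{i+1}\le\kappa_w^{\gamma_i}+\gamma_i/4.\tag{10}$$

*Proof.* For $i=0$, inequality (4) gives $\|L_0-\kappa_w^{\gamma_0}\|_\infty\le n^2\Lambda/\varepsilon\le\gamma_0-1$.

Suppose (6) holds in round $i$ and that round is good. Fix $u\ne v$, and write $\gamma=\gamma_i$ and $\kappa=\kappa_w^\gamma(u,v)$.

*Lower bound.* If $o$ enters the minimum defining $L_{i+1}(u,v)$, then every set feasible for $o$ splits $\{u,v\}$. By (7) and $h\ge g$, we have $y_o\ge F_w(o)\ge\kappa$.

*Upper bound.* Let $X^*$ attain $\kappa$. Put $k=\gamma\lfloor L_i(u,v)/\gamma\rfloor$, and choose $r$ so that $k$ is a level. Choose $N\in\mathcal N$ with $N\le|X^*|\le1.005N$.

The vertices $u,v$ lie in one $k$-class $C$, and they witness the label $o^*=(k,C,X^*\cap C)$. Since $\psi(1+t)\le t^2/2$ for $t\ge0$,
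$$F_w(o^*)\le\kappa+10^4\gamma\cdot\frac{0.005^2}2=\kappa+\frac\gamma8.$$
By (6), $\kappa\le k+2\gamma$, so $s_w(o^*)\le2.5\gamma$. By (G3), $o^*$ is published, and (7) gives $y_{o^*}\le\kappa+\gamma/4$. This proves (10).

*Next round.* By (10) and (4),
$$\|L_{i+1}-\kappa_w^{\gamma_{i+1}}\|_\infty\le\frac{\gamma_i}4+10^4\eta\gamma_i\ln n=\frac{\gamma_i}2\le\gamma_{i+1}-1.\qquad∎$$

**Accuracy.** There are $Q=15|\mathcal N|(T+1)=O(\log^3n)$ sampler calls. By Lemmas 7 and 9, applied to the first step that is not good, the transcript fails to be good with probability at most
$$n^2e^{-\Lambda}+O(Qn^2\Lambda e^{-\Lambda}).$$
Choose $K$ so that both this quantity and $12Qn^2e^{-\Lambda}$ are at most $\delta/2$. On a good transcript, (10) and (4) give
$$0\le\hat\lambda-\lambda_w\le\frac{\gamma_T}4+10^4\gamma_T\ln n=O\!\left(\frac{\Lambda^3\log^3n}\varepsilon\right).$$

**Privacy.** Fix neighbors $w,w'$ and a full transcript that is good for $w$. Along this transcript both inputs use the same contexts, and each context satisfies (6) by Lemma 9.

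Step 1 contributes at most $\varepsilon/2$ to the log-likelihood ratio. Since $\sum_{i\le T}1/\gamma_i\le1/(\eta\gamma_*)$, Lemma 8 bounds the contribution of all sampler calls by
$$\frac{15|\mathcal N|\cdot12288\,\Lambda^3}{\eta\gamma_*}+12Qn^2e^{-\Lambda}\le\frac\varepsilon2+\frac\delta2.$$

For an event $\mathcal E$, let $q$ be the probability on input $w$ that $\mathcal E$ occurs and the transcript is good for $w$. Integrating the likelihood bound gives $e^{-\delta/2}q\le e^\varepsilon\Pr_{w'}[\mathcal E]$. As $q\le1$, this implies $q\le e^\varepsilon\Pr_{w'}[\mathcal E]+\delta/2$. Therefore
$$\Pr\nolimits_w[\mathcal E]\le q+\delta/2\le e^\varepsilon\Pr\nolimits_{w'}[\mathcal E]+\delta.$$
The ordered pair $(w,w')$ was arbitrary, so Theorem 1 follows. ∎

## 6. A synthetic tree, and what remains open

Let $\alpha$ be the error bound in Theorem 1.

**Corollary 10.** There is a polynomial-time $(\varepsilon,\delta)$-DP mechanism that outputs a weighted tree $H$ on $V$ such that, with probability at least $1-\delta$, we have $\lambda_w\le\lambda_H\le\lambda_w+\alpha$ for all pairs.

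*Proof.* Take a maximum spanning tree for the weights $\hat\lambda_+$. This is post-processing. Assume the event of Theorem 1. The value $\lambda_H(u,v)$ is the least weight on the tree path from $u$ to $v$. By the maximum spanning tree property it is at least $\hat\lambda(u,v)\ge\lambda_w(u,v)$. A minimum $u$–$v$ cut of $w$ splits some edge $\{a,a'\}$ of that path, and this edge has weight at most $\lambda_w(a,a')+\alpha\le\lambda_w(u,v)+\alpha$. ∎

Deleting the edges of $H$ lighter than $k$ gives approximate $k$-edge-connected components, for all $k$ at once. Pairs with $\lambda_w\ge k$ stay together, and pairs with $\lambda_w<k-\alpha$ are separated. The tree preserves values only. Its bipartitions need not be near-minimum cuts of $w$, so there is no conflict with the $\Omega(n)$ lower bound of [DMN23].

For constant $\varepsilon$ and inverse-polynomial $\delta$, the upper bound is now $O(\log^6n)$, against the $\Omega(\log^{3/2}n)$ lower bound of [A+26]. We have not optimized the exponent, and its exact value remains open. Our proof needs $\delta>0$, so the corresponding question for pure differential privacy also remains open.
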